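\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\ps}{\texttt{PSPACE}}
\newcommand{\lmbs}{\texttt{LMBS}}
\newcommand{\ssat}{\texttt{MAX-S2SAT}}
\newcommand{\lam}{\mathcal{L}}
\newcommand{\mat}{\mathcal{M}}
\newcommand{\cells}{\mathscr{S}}
\newcommand{\dense}{\mathscr{D}}
\newcommand{\pol}{\mathcal{P}}
\newcommand{\inst}{\mathcal{I}_{\phi}}
\newcommand{\expect}{\mathbb{E}}
\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\unsat}{unsat}

\title{Laminar Bayesian Online Selection with Arbitrary Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A vendor receives offers in a known order, with values drawn independently from known distributions, and must accept or reject each one immediately. The accepted offers have to form an independent set of a laminar matroid. We ask how closely a polynomial-time vendor can approach the optimal online policy, the ``philosopher''. Approximation schemes were known for laminar families of constant depth~\cite{ANSS} and for arrival orders that are ``left-to-right'' or nearly so~\cite{DP}. The general case was left open.

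We give an approximation scheme for every laminar matroid and every arrival order. The scheme is efficient: it obtains a $1-\eps$ fraction of the philosopher's gain in time $f(\eps)$ times a fixed polynomial in the input size. We also show that no fully polynomial scheme exists unless $\texttt{P}=\ps$, even for laminar families of depth two.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Think of a vendor who can serve only so many clients in each neighborhood, in each city and in each region. Clients come one at a time, and the vendor knows in advance their order and the distribution of each client's offer. Nested limits of this kind define a \emph{laminar matroid}. The vendor's task is to decide, on each arrival, whether the offer is worth the capacity that it uses.

The traditional benchmark for the vendor is the \emph{prophet}, who sees all offers beforehand. Half of the prophet's expected gain is attainable for a single item~\cite{KS} and for any matroid~\cite{KW}, and already for a single item the constant cannot be raised. This loss comes from missing information, so it does not tell us whether a policy could be improved. A benchmark that does is the \emph{philosopher}, who has the vendor's information and unbounded computing power.

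Anari, Niazadeh, Saberi and Shameli~\cite{ANSS} began the study of this benchmark for laminar matroids. They gave a Polynomial-Time Approximation Scheme (PTAS) for laminar families of constant depth, and another for production constrained instances. DeHaan and Pashkovich~\cite{DP} allowed any depth, provided that the order is \emph{left-to-right}, meaning that the elements of each constraint arrive consecutively. Their most general theorem covers the instances where each element lies in a bounded number of constraints inside which the order is not left-to-right. Clients from different places usually arrive interleaved, however. \emph{Can the vendor match the philosopher up to a factor $1-\eps$ with no assumption on the depth or on the order?}

\subsection{Our Results}

We show that the answer is yes. For every laminar matroid and every arrival order, we compute a policy that gains at least $1-\eps$ times as much as the philosopher, in time
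\[
  2^{2^{O(\eps^{-5}\log(1/\eps))}}\cdot N^{O(1)},
\]
where $N$ is the input size, see Theorem~\ref{thm:eptas}. To our knowledge, the best earlier guarantee for general instances was the factor $1/2$ inherited from~\cite{KW}.

Our scheme is an Efficient PTAS (EPTAS), since the exponent of $N$ is an absolute constant. In the schemes of~\cite{ANSS,DP} the exponent grows with $1/\eps$, so this feature is new also for the classes treated there. The price is a doubly exponential dependence on $\eps$. We leave open whether a singly exponential dependence is possible.

Behind the scheme is a structural fact. The linear programs of~\cite{ANSS} enforce the constraints of small capacity exactly and the others in expectation. We prove that their gap tends to $1$ as the capacity threshold grows, uniformly over all laminar matroids, orders and distributions, see Theorem~\ref{thm:gap}.

On the negative side, we prove that approximating the philosopher's gain on $n$ elements within a factor $1-n^{-9}$ is \ps-hard, see Theorem~\ref{thm:hard}. This holds for a partition matroid with one additional global constraint. Hence neither our scheme nor the constant-depth scheme of~\cite{ANSS} can be made fully polynomial, unless $\texttt{P}=\ps$. Hardness for laminar matroids was left open in~\cite{ANSS}. It is also the laminar part of a question of Gupta, which is recorded in~\cite{DP} and answered there for graphic matroids.

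\subsection{Our Techniques}

\subsubsection{EPTAS for Laminar Bayesian Selection}
We keep the outline of~\cite{ANSS,DP}: solve a linear program, run independent policies on the constraints, or \emph{bins}, of capacity at most some $k$, and show that larger bins rarely overflow. This is easy for bins of capacity far above $k$. The difficulty lies with \emph{medium} bins, say of capacity $2k$. In~\cite{ANSS} they are avoided by thresholds that grow with the depth. In~\cite{DP} they are handled by proving that optimal policies for left-to-right orders select a concentrated number of elements. The same paper shows that this concentration fails badly for other orders.

We do not use concentration of optimal policies. Instead, we choose $k$ after solving the linear program, so that the medium bins are almost redundant. We inflate the fractional solution by a large constant and measure how much of its value fits under the capacities up to $k$. This quantity is bounded and monotone in $k$, so it is nearly constant over some long range of capacities. The pigeonhole step is in the spirit of the shifting technique~\cite{HM}. For such a range, an exchange argument splits the offers into three groups, see Lemma~\ref{lem:split}. The first group lies in small bins whose \emph{full} capacities nearly fit into every medium bin. The second uses a tiny fraction of each small or medium capacity in expectation. The third has negligible value.

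Offers of the second group could still be accepted in rare, large bursts. We remove the bursts by cutting the run of a policy into pieces and playing one random piece, see Lemma~\ref{lem:burst}. After that, Chebyshev's inequality suffices.

These ideas already give a PTAS. To make it efficient, we merge small bins according to a random hash function, which leaves a bounded number of states, see Lemma~\ref{lem:hash}. This step adapts color-coding~\cite{AYZ}.

\subsubsection{Hardness of Laminar Bayesian Selection}
As in the reduction of~\cite{DP} for graphic matroids, which builds on~\cite{PPSW}, we start from Stochastic Max 2SAT. Early selections encode a truth assignment, and later elements, whose values are rarely nonzero, evaluate it. In a graph a single edge can test a clause. Our constraints are too simple for that, so we test clauses through the competition of \emph{two} rare offers for the last unit of capacity. We arrange the order so that the second-order term of the expected gain counts the unsatisfied clauses, see Lemma~\ref{lem:phase2}.

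\subsection{Further Related Work}

For online bipartite matching, Papadimitriou, Pollner, Saberi and Wajc~\cite{PPSW} beat the factor $1/2$ against the philosopher and showed that some constant factor is \ps-hard. For a single item, there is a PTAS when the order is random~\cite{DGRTT} and an EPTAS when the vendor chooses the order~\cite{SS}. Recent papers prove $\#\texttt{P}$-hardness of exact optimization for random order~\cite{TY} and for divisible items~\cite{OSS}. The latter also gives a $2/3$-approximation in its setting. These models do not include laminar constraints.

\section{Problem Definition and Preliminaries}

An instance of \textsc{Laminar Matroid Bayesian Selection} (\lmbs) is denoted by $\mat=(U,\lam,c)$. The elements $u_1,\ldots,u_n$ of $U$ arrive in this order. The members of $\lam$, called \emph{bins}, are subsets of $U$, and any two of them are nested or disjoint. Each bin $B$ has an integer capacity $c(B)$. A set $I$ is \emph{independent} if $|I\cap B|\le c(B)$ for all bins $B$. The \emph{depth} of $\lam$ is the largest number of bins that share an element.

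Element $u_t$ has a value $v_t\ge0$, revealed on arrival. The values are independent. Their distributions have finite support and are listed explicitly, with rational values and rational probabilities $p_{t,v}=\prob[v_t=v]$. A \emph{policy} irrevocably selects or rejects each element on arrival and keeps the selected set independent. It may flip coins of rational bias. Its \emph{gain} is the total value selected, and $OPT_\mat$ is the largest expected gain of a policy.

We say that $\mat$ is in \emph{normal form} if every element lies in a bin of capacity $1$, and $1\le c(A)<c(B)$ whenever $A\subsetneq B$ are bins. We may assume this. Indeed, delete the elements of bins of capacity $0$ and all empty bins, add every singleton with capacity $1$, keep the smallest capacity for any repeated set, and delete each bin that lies strictly inside a bin of no larger capacity. There are at most $2n$ bins. The bins of capacity $1$, called \emph{unit bins}, partition $U$.

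For $k\ge1$, let $\cells_k$ be the family of inclusion-wise maximal bins of capacity at most $k$. It partitions $U$, and every bin of capacity above $k$ is a union of its members.

An \emph{offer} is a pair $(t,v)$ with $p_{t,v}>0$. A policy \emph{accepts} $(t,v)$ if $v_t=v$ and it selects $u_t$. Its \emph{marginal vector} lists the probability of this event for each offer. For a vector $x$ indexed by offers and a set $Z$ of offers, we write
\[
  x(Z):=\sum_{(t,v)\in Z}x_{t,v}\qquad\text{and}\qquad \val(x):=\sum_{(t,v)}v\,x_{t,v},
\]
and $x|_Z$ denotes $x$ with the coordinates outside $Z$ set to zero. In such expressions a bin stands for the set of offers of its elements. A policy with marginal vector $x$ has expected gain $\val(x)$.

A \emph{policy for a bin} $A$ sees only the elements of $A$ and obeys only the bins contained in $A$. Let $\pol^A$ be the set of marginal vectors of such policies. We use two simple operations.
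\begin{itemize}
\item \emph{Restriction.} If $x\in\pol^A$ and $A'\subseteq A$ is a bin, then $x|_{A'}\in\pol^{A'}$, because the values in $A\setminus A'$ can be simulated. The same applies to a policy for all of $U$.
\item \emph{Thinning.} We may simulate a policy and carry out each of its acceptances only with a probability that depends on the offer. This lowers the coordinates of the marginal vector by any desired factors.
\end{itemize}

\section{Laminar Bayesian Selection in Any Order}\label{sec:eptas}

Throughout this section, $1/\eps$ is an integer and $\eps\le1/20$.

\subsection{Warm-Up: Bins of Bounded Capacity}

The \emph{state} of a bin $A$ is the set of unit bins inside $A$ from which an element has been selected. It determines the remaining capacity of every bin inside $A$. Define the \emph{$K$-width} of an instance as the largest number of unit bins inside a member of $\cells_K$. If the $K$-width is $w$, then every bin of capacity at most $K$ has at most $(w+1)^K$ states. The width can be as large as $n$, but a small loss in gain makes it independent of $n$.

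\begin{lemma}\label{lem:hash}
Given $\mat$, $K$ and $\eps$, one can construct in polynomial time a list of $O(n^2)$ instances $\mat_h$ in normal form, with the same elements, order and distributions as $\mat$, such that:
\begin{enumerate}
\item[(a)] every independent set of $\mat_h$ is independent in $\mat$;
\item[(b)] every $\mat_h$ has $K$-width at most $(K^5/\eps)^K$;
\item[(c)] $OPT_{\mat_h}\ge(1-\eps)\,OPT_\mat$ for some $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g:=K^4/\eps$. Take a prime $q$ with $2n<q\le4n$ and number the bins by distinct residues modulo $q$. Let $h$ range over the functions $i\mapsto((ai+b)\bmod q)\bmod g$ with $1\le a<q$ and $0\le b<q$. For uniformly random $a$ and $b$, two given distinct bins get the same value of $h$ with probability at most $1/g$~\cite{CW}.

Let $B$ be a bin inside $A\in\cells_K$, and let $A=B_0\supsetneq B_1\supsetneq\cdots\supsetneq B_j=B$ be all bins between them. Then $j<K$, since capacities strictly decrease. The \emph{label} of $B$ is the sequence
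\[
  A,\ (c(B_1),h(B_1)),\ \ldots,\ (c(B_j),h(B_j)).
\]
Bins with the same label have the same capacity. To form $\mat_h$, replace the bins with label $\sigma$ by their union $U_\sigma$, with that common capacity. Keep all bins of capacity above $K$. This only tightens the constraints, which gives~(a).

If $\sigma$ is a prefix of $\sigma'$, then $U_{\sigma'}\subseteq U_\sigma$. Conversely, if $U_\sigma$ and $U_{\sigma'}$ share an element, then $\sigma$ and $\sigma'$ are labels of nested bins, so one is a prefix of the other. Hence the new family is laminar. It is in normal form once we keep only the smallest capacity for each repeated set, and $\cells_K$ consists of the same sets as before. At most $\sum_{j<K}(Kg)^j\le(Kg)^K$ labels start with a given $A$, which gives~(b).

For~(c), choose $h$ at random, simulate an optimal policy for $\mat$, and copy each of its selections that is feasible in $\mat_h$. Condition on the values and on the set $I$ chosen by the simulated policy; both are independent of $h$. Fix $A\in\cells_K$. At most $K^2$ bins inside $A$ meet $I$, so $h$ is injective on them with probability at least $1-K^4/g=1-\eps$. In that case, for each label $\sigma$ starting with $A$, at most one bin with label $\sigma$ meets $I$. Then $I$ obeys every bin of $\mat_h$ that meets $A$, and all selections in $I\cap A$ are copied. Thus the expected gain, averaged over $h$, is at least $(1-\eps)\,OPT_\mat$.\qed
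\end{proof}

If all capacities are bounded by a constant $K$, then dynamic programming on each $\mat_h$ already gives an EPTAS. The rest of this section deals with unbounded capacities.

\subsection{Linear Programming Formulation and Rounding Algorithm}

\subsubsection{The Relaxation}
For a set $Z$ of offers and an integer $s\ge0$, let $\pol^A(Z,s)$ be the set of marginal vectors of policies for $A$ that never accept more than $s$ offers from $Z$. In particular, $\pol^A=\pol^A(\emptyset,0)$. The next statement is the linear program for optimal policies from~\cite{ANSS}, with one counter added to the state. Its proof is in the appendix.

\begin{proposition}\label{prop:lp}
Suppose that the bin $A$ has at most $W$ states. Then $\pol^A(Z,s)$ is the projection of a polytope whose description can be written in time polynomial in $W$ and $N$. Given a rational point of $\pol^A(Z,s)$, a policy witnessing its membership can be computed and run in time polynomial in $W$, $N$ and the size of the point.
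\end{proposition}

We use the following member of the hierarchy of relaxations in~\cite{ANSS}.
\begin{equation}\label{lp}\tag{$LP_K$}
\begin{aligned}
 &\text{maximize}   &&\val(x)\\
 &\text{subject to} &&x(B)\le c(B) &&\text{for all } B\in\lam,\\
 &                  &&x|_A\in\pol^A &&\text{for all } A\in\cells_K.
\end{aligned}
\end{equation}
Let $LP_K(\mat)$ be its optimal value. By restriction, the marginal vector of any policy is feasible, so $LP_K(\mat)\ge OPT_\mat$. From now on we fix
\[
  \rho:=\eps^{-4},\qquad J:=\eps^{-5},\qquad K:=\rho^J.
\]

\subsubsection{Small, Medium and Big Bins}
Let $x$ be feasible for~\eqref{lp}. For an integer $k\ge1$, define
\[
  \Psi(k):=\max\bigl\{\val(y)\;:\;0\le y\le\eps^{-3}x,\quad y(B)\le c(B)\text{ for all bins $B$ with }c(B)\le k\bigr\}.
\]
The function $\Psi$ is non-increasing and takes values in $[0,\eps^{-3}\val(x)]$. The differences $\Psi(\rho^j)-\Psi(\rho^{j+1})$ for $j=1,\ldots,J$ therefore sum to at most $\eps^{-3}\val(x)$. Hence some $k\in\{\rho,\rho^2,\ldots,\rho^J\}$ satisfies
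\begin{equation}\label{eq:flat}
  \Psi(k)-\Psi(\rho k)\le\eps^2\val(x).
\end{equation}
Fix such a $k$. Call a bin $B$ \emph{small} if $c(B)\le k$, \emph{medium} if $k<c(B)\le\rho k$, and \emph{big} if $c(B)>\rho k$.

\subsubsection{Dense Bins and Sparse Offers}
Let $y$ attain the maximum in $\Psi(\rho k)$. Call a small bin $D$ \emph{dense} if $y(D)\ge(1-\eps)c(D)$. Let $\dense$ be the family of inclusion-wise maximal dense bins; these are pairwise disjoint. An offer $(t,v)$ for which $u_t$ lies in no dense bin is called
\[
  \text{\emph{sparse} if } y_{t,v}\ge\frac{x_{t,v}}{2\eps^3},\qquad\text{and \emph{removed} otherwise.}
\]
Let $Z$ be the set of sparse offers and $R$ the set of removed offers.

\subsubsection{Algorithm}
Algorithm~\ref{alg} combines these steps. From Step~\ref{step:scale} on, and in its analysis, bins and capacities are those of $\mat'$. Note that $\eps k$ is a positive integer.

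\medskip
\begin{algorithm}[H]
\caption{ALG($\mat$, $\eps$)}\label{alg}
Solve~\eqref{lp} for each instance from Lemma~\ref{lem:hash}. Let $\mat'$ be an instance with the largest optimal value, and let $x$ be an optimal solution for it\label{step:lp}\;
Find $k\in\{\rho,\ldots,\rho^J\}$ satisfying~\eqref{eq:flat}, and compute $y$, $\dense$, $Z$ and $R$\label{step:scale}\;
Set $\tilde x:=(1-\eps)(x-x|_R)$. For each $A\in\cells_k$, compute a policy $\pi_A$ for $A$ that has marginal vector $\tilde x|_A$ and never accepts more than $\eps k$ sparse offers\label{step:policies}\;
Simulate the policies $\pi_A$ on the arriving values with independent coins, and call their acceptances \emph{suggestions}. \emph{Retain} each suggestion independently with probability $1-6\eps$. Select a retained element if this is feasible in $\mat'$\label{step:run}\;
\end{algorithm}
\medskip

In Step~\ref{step:run}, each $\pi_A$ proceeds as if all of its suggestions were selected. The runs of different policies $\pi_A$ are therefore independent.

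\subsection{Analysis}

\subsubsection{Losses from Removing Offers in Step~\ref{step:scale}}
The following lemma is the only place where we use~\eqref{eq:flat}.

\begin{lemma}\label{lem:split}
The following hold.
\begin{enumerate}
\item[(a)] For every medium bin $B$, we have $\sum_{D\in\dense,\,D\subseteq B}c(D)\le c(B)/(1-\eps)$.
\item[(b)] For every small or medium bin $B$, we have $x(Z\cap B)\le2\eps^3c(B)$.
\item[(c)] $\val(x|_R)\le\eps\val(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $y$ satisfies $y(B)\le c(B)$ for all small and medium bins. Part~(a) follows because the members of $\dense$ are disjoint and satisfy $c(D)\le y(D)/(1-\eps)$. Part~(b) follows because $x\le2\eps^3y$ on $Z$.

For~(c), we check that $y':=y+\eps\,x|_R$ is feasible for the program defining $\Psi(k)$. On $R$ we have $y'\le(\eps^{-3}/2+\eps)x\le\eps^{-3}x$, and elsewhere $y'=y$. Let $B$ be a small bin. If $B$ is dense, then it contains no removed offer, so $y'(B)=y(B)\le c(B)$. Otherwise,
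\[
  y'(B)\le(1-\eps)c(B)+\eps\,x(B)\le c(B).
\]
Hence $\Psi(k)\ge\val(y')=\Psi(\rho k)+\eps\val(x|_R)$. Comparing this with~\eqref{eq:flat} proves~(c).\qed
\end{proof}

\subsubsection{Existence of the Policies in Step~\ref{step:policies}}
Lemma~\ref{lem:split}(b) bounds the number of accepted sparse offers in expectation. The next lemma turns it into a bound that always holds. All marginals shrink by the same factor, so the lemma is useful however unequal the values are.

\begin{lemma}\label{lem:burst}
Let $A$ be a bin, $z\in\pol^A$, $Z$ any set of offers, and $s\ge1$ an integer. Then $z/\mu\in\pol^A(Z,s)$ for some $\mu$ with $1\le\mu\le1+z(Z)/s$.
\end{lemma}

\begin{proof}
Let $\pi$ be a policy for $A$ with marginal vector $z$. Set $\tau_0:=0$. For $i\ge1$, let $\tau_i$ be the time at which the number of offers from $Z$ accepted by $\pi$ reaches $i\cdot s$, with $\tau_i:=\infty$ if this never happens. Let $q_i:=\prob[\tau_i<\infty]$ and $\mu:=\sum_{i\ge0}q_i$. If $L$ is the total number of offers from $Z$ that $\pi$ accepts, then
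\[
  \mu=1+\expect\bigl[\lfloor L/s\rfloor\bigr]\le1+z(Z)/s.
\]

Define a policy $\pi'$ as follows. Before any arrival, it draws $i$ with probability $q_i/\mu$. It then draws a fictitious history of $\pi$, consisting of values and coin flips up to and including time $\tau_i$, conditioned on $\tau_i<\infty$. It rejects all real elements up to and including that time. Afterwards it continues $\pi$ from the fictitious history on the real values, and copies its decisions up to and including time $\tau_{i+1}$. It rejects all later elements.

The policy $\pi'$ selects a subset of a set selected by $\pi$, so it is feasible. It accepts at most $s$ offers from $Z$. Since $\tau_i$ is a stopping time and the values are independent, for given $i$ the fictitious history followed by the real continuation is distributed as a run of $\pi$ conditioned on $\tau_i<\infty$. So $\pi'$ accepts an offer $(t,v)$ with probability
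\[
  \sum_{i:\,q_i>0}\frac{q_i}{\mu}\,\prob[\pi\text{ accepts }(t,v),\ \tau_i<t\le\tau_{i+1}\mid\tau_i<\infty]
  =\frac1\mu\sum_{i\ge0}\prob[\pi\text{ accepts }(t,v),\ \tau_i<t\le\tau_{i+1}].
\]
In every run exactly one $i$ satisfies $\tau_i<t\le\tau_{i+1}$, so this equals $z_{t,v}/\mu$.\qed
\end{proof}

\begin{corollary}\label{cor:policies}
For every $A\in\cells_k$, we have $\tilde x|_A\in\pol^A(Z,\eps k)$.
\end{corollary}

\begin{proof}
Since $k\le K$, the bin $A$ lies inside a member of $\cells_K$. So $x|_A\in\pol^A$ by restriction. Apply Lemma~\ref{lem:burst} with $z=x|_A$ and $s=\eps k$. By Lemma~\ref{lem:split}(b) we have $z(Z)\le2\eps^3k$, and hence $\mu\le1+2\eps^2\le1/(1-\eps)$. Thus $\tilde x|_A\le z/\mu$, and thinning gives the claim.\qed
\end{proof}

The algorithm does not need to sample conditioned histories. It finds the policies $\pi_A$ through Proposition~\ref{prop:lp}.

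\subsubsection{Losses from Full Bins in Step~\ref{step:run}}

\begin{lemma}\label{lem:block}
Let $u_t\in A_0\in\cells_k$. Condition on any run of $\pi_{A_0}$, including the values in $A_0$, in which $u_t$ is suggested, and on $u_t$ being retained. Then $u_t$ is selected with probability at least $1-6\eps$.
\end{lemma}

\begin{proof}
The conditioning affects neither the other policies nor the other retention coins. For a medium or big bin $B$ containing $u_t$, let $X_B$ be the number of suggestions in $B\setminus\{u_t\}$ over the whole sequence, and let $Y_B$ be the number of those that are retained. Every small bin containing $u_t$ lies inside $A_0$ and is obeyed by $\pi_{A_0}$. So if $u_t$ is not selected, then $Y_B\ge c(B)$ for some medium or big bin $B$ containing $u_t$.

Fix a medium or big bin $B$ containing $u_t$ and write $c:=c(B)$. Put $\kappa:=k$ if $B$ is medium and $\kappa:=\rho k$ if $B$ is big, so that $\kappa<c$. We first show that
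\begin{equation}\label{eq:suggestions}
  \prob[X_B>(1+4\eps)c]\le2\eps^2\kappa/c.
\end{equation}
We use that a sum $L$ of independent random variables with values in $[0,b]$ has variance at most $b\,\expect[L]$.

\textbf{Case $B$ is medium.} Every member of $\dense$ that meets $B$ lies inside $B$. Being small, it is obeyed by one of the policies $\pi_A$. By Lemma~\ref{lem:split}(a), at most $c/(1-\eps)$ suggestions in $B$ come from dense bins. Removed offers are never suggested, so all other suggestions are sparse. At most $\eps k\le\eps c$ of these come from $A_0$. Let $L$ be the number of sparse suggestions in $B\setminus A_0$. It is a sum of independent variables with values in $[0,\eps k]$, and $\expect[L]\le2\eps^3c$ by Lemma~\ref{lem:split}(b). Since $1/(1-\eps)+\eps+2\eps^3\le1+3\eps$, Chebyshev's inequality gives
\[
  \prob[X_B>(1+4\eps)c]\le\prob\bigl[L-\expect[L]>\eps c\bigr]\le\frac{\eps k\cdot2\eps^3c}{\eps^2c^2}=\frac{2\eps^2\kappa}{c}.
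\]

\textbf{Case $B$ is big.} At most $k\le\eps c$ suggestions come from $A_0$. Let $L$ be the number of suggestions in $B\setminus A_0$. It is a sum of independent variables with values in $[0,k]$, and $\expect[L]\le x(B)\le c$. Hence
\[
  \prob[X_B>(1+4\eps)c]\le\prob\bigl[L-\expect[L]>\eps c\bigr]\le\frac{k}{\eps^2c}=\frac{\eps^2\kappa}{c}.
\]

This proves~\eqref{eq:suggestions}. Given any value $X_B\le(1+4\eps)c$, the variable $Y_B$ is binomial with mean at most $(1-6\eps)(1+4\eps)c\le(1-2\eps)c$, and so with variance at most $c$. It then exceeds $(1-\eps)c$ with probability at most $1/(\eps^2c)$, which is at most $\eps^2\kappa/c$ because $\kappa\ge\eps^{-4}$. Therefore
\begin{equation}\label{eq:retained}
  \prob[Y_B>(1-\eps)c(B)]\le3\eps^2\kappa/c(B).
\end{equation}

The medium bins containing $u_t$ form a chain. Go down this chain, marking the first bin and then each bin whose capacity is at most $1-\eps$ times that of the last marked bin. Every bin $B'$ of the chain lies in a marked bin $B$ with $c(B')>(1-\eps)c(B)$. Thus $Y_{B'}\ge c(B')$ implies $Y_B>(1-\eps)c(B)$. The marked capacities exceed $\kappa$ and decrease geometrically, so the bounds~\eqref{eq:retained} for the marked bins sum to at most
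\[
  3\eps^2\sum_{j\ge0}(1-\eps)^j=3\eps.
\]
The same argument applies to the chain of big bins containing $u_t$, for a total of $6\eps$.\qed
\end{proof}

\subsubsection{Putting Everything Together}

\begin{theorem}\label{thm:gap}
Let $K=\eps^{-4/\eps^5}$. Every \lmbs{} instance $\mat$ in normal form satisfies
\[
  (1-14\eps)\,LP_K(\mat)\le OPT_\mat\le LP_K(\mat).
\]
More precisely, for every feasible solution $x$ of~\eqref{lp}, Steps~\ref{step:scale}--\ref{step:run} with $\mat'=\mat$ give a policy of expected gain at least $(1-14\eps)\val(x)$.
\end{theorem}

\begin{proof}
The analysis above uses only that $x$ is feasible; it does not use the width. By Corollary~\ref{cor:policies} the policies $\pi_A$ exist. An offer $(t,v)$ is suggested with probability $\tilde x_{t,v}$, and then retained with probability $1-6\eps$. By Lemma~\ref{lem:block}, it is accepted with probability at least $(1-6\eps)^2\tilde x_{t,v}$. By Lemma~\ref{lem:split}(c), the expected gain is at least
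\[
  (1-6\eps)^2\val(\tilde x)\ge(1-6\eps)^2(1-\eps)^2\val(x)\ge(1-14\eps)\val(x).
\]
The upper bound on $OPT_\mat$ was noted after~\eqref{lp}.\qed
\end{proof}

\begin{theorem}\label{thm:eptas}
There is an EPTAS for \lmbs{} with arbitrary laminar families and arbitrary arrival orders. On an instance $\mat$ of size $N$, Algorithm~\ref{alg} has expected gain at least $(1-15\eps)\,OPT_\mat$ and runs in time $2^{2^{O(\eps^{-5}\log(1/\eps))}}\cdot N^{O(1)}$.
\end{theorem}

\begin{proof}
The selected set is independent in $\mat'$, and hence in $\mat$ by Lemma~\ref{lem:hash}(a). By Lemma~\ref{lem:hash}(c),
\[
  \val(x)=\max_h LP_K(\mat_h)\ge\max_h OPT_{\mat_h}\ge(1-\eps)\,OPT_\mat.
\]
Theorem~\ref{thm:gap}, applied to $\mat'$, now gives the bound on the gain.

By Lemma~\ref{lem:hash}(b), every bin of capacity at most $K$ in any $\mat_h$ has at most
\[
  W=\bigl((K^5/\eps)^K+1\bigr)^K=2^{O(K^2\log K)}
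\]
states. Step~\ref{step:lp} solves $O(n^2)$ linear programs, Step~\ref{step:scale} solves $J+1$, and Step~\ref{step:policies} solves at most $n$. By Proposition~\ref{prop:lp}, each has size polynomial in $W$ and $N$, and Step~\ref{step:run} takes time polynomial in $W$ and $N$ as well. Substituting $K=2^{O(\eps^{-5}\log(1/\eps))}$ finishes the proof.\qed
\end{proof}

Only Step~\ref{step:run} uses randomness. In particular, the number $(1-14\eps)\val(x)$ is computed deterministically, and it lies between $(1-15\eps)\,OPT_\mat$ and $OPT_\mat$.

\section{Hardness of Laminar Bayesian Selection}\label{sec:hard}

We now show that the dependence on $1/\eps$ in Theorem~\ref{thm:eptas} cannot be made polynomial, unless $\texttt{P}=\ps$.

\begin{theorem}\label{thm:hard}
It is \ps-hard to approximate $OPT_\mat$ within a factor $1-n^{-9}$ for \lmbs{} instances with $n$ elements. This holds even if $\lam$ consists of $U$ and disjoint bins of capacity $1$, and every distribution has at most two atoms. Moreover, no polynomial-time policy achieves this factor on all such instances unless $\texttt{BPP}=\ps$.
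\end{theorem}

\subsection{\ps-Hard Problem: \ssat}

An instance of Stochastic Max 2SAT (\ssat) is a formula $\phi$ with $m\ge1$ clauses, each with one or two literals, over variables $z_1,\ldots,z_d$, where $d\ge2$ is even. The variables are set in order. A player who sees all earlier variables sets those of odd index, and independent fair coins set those of even index. Let $OPT(\phi)$ be the largest expected number of satisfied clauses that the player can achieve. Random play shows that $OPT(\phi)\ge m/2$. We use the following result, which DeHaan and Pashkovich derive from its analogue for 3SAT in~\cite{PPSW}.

\begin{lemma}[\cite{DP}]\label{lem:ssat}
For some absolute constant $\alpha\in(0,1)$, approximating $OPT(\phi)$ within a factor $\alpha$ is \ps-hard.
\end{lemma}

\subsection{Reduction from \ssat{} to \lmbs}

Make a list of ordered pairs of literals. It has one pair $(\ell,\ell')$ for each clause $\ell\vee\ell'$, where $\ell'=\ell$ for a clause with one literal. It also has $m$ copies of $(z_i,\neg z_i)$ for each $i$. The list has length $r:=m(d+1)$. Put
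\[
  T:=4dr\qquad\text{and}\qquad p:=T^{-4}.
\]
The instance $\inst$ has a bin $B_\ell$ of capacity $1$ for each of the $2d$ literals $\ell$. These bins partition $U$, and $U$ has capacity $d+1$. The elements arrive in two phases.

\textbf{First Phase.} For $i=1,\ldots,d$, an element $a_{z_i}\in B_{z_i}$ arrives, followed by an element $a_{\neg z_i}\in B_{\neg z_i}$. For even $i$, the value of $a_{z_i}$ is $4pr+mp^2$ (\emph{heads}) or $4pr-mp^2$ (\emph{tails}), each with probability $1/2$. All other elements of this phase have value $4pr$.

\textbf{Second Phase.} There is one round for each pair in the list. In a round, every bin $B_\ell$ receives a \emph{low} element and a \emph{high} element. With probability $p$, a low element has value $1$ and a high element has value $2$; otherwise the value is $0$. The round for the pair $(\ell,\ell')$ is ordered as follows:
\begin{enumerate}
\item the high elements of all bins other than $B_{\ell'}$;
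\item the low element of $B_\ell$;
\item the high element of $B_{\ell'}$;
\item the low elements of all bins other than $B_\ell$.
\end{enumerate}
Within the round, items 2 and 3 form the only pair in which a low element precedes a high one.

The second phase has $T$ elements, so $n=T+2d$.

\subsection{Optimal Online Policy in the Second Phase}

Let $S$ be the set of literals $\ell$ for which $a_\ell$ is selected in the first phase. Let $F(S)$ be the optimal expected gain in the second phase given $S$. Let $Q(S)$ be the number of pairs in the list with both literals outside $S$, and put
\[
  \Gamma:=\binom{2rd}{2}+\binom{rd}{2}+d^2\binom r2\le3r^2d^2.
\]

\begin{lemma}\label{lem:phase2}
If $|S|=d+1$, then $F(S)=0$. If $|S|<d$, then $F(S)\le3pr(2d-|S|)$. If $|S|=d$, then
\[
  F(S)=3prd-p^2\bigl(\Gamma+Q(S)\bigr)+\xi\qquad\text{for some }\xi\in[0,p^2/T].
\]
\end{lemma}

\begin{proof}
If $|S|=d+1$, no capacity remains. In general, only the bins $B_\ell$ with $\ell\notin S$ can be used, and the second-phase elements of each have total expected value $3pr$. This gives the second claim.

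Let $|S|=d$. At most one more element can be selected, from among the $2rd\le T$ second-phase elements of the $d$ unused bins. Let $b_1,\ldots,b_{2rd}\in\{1,2\}$ be their nonzero values in arrival order. Their total expected value is at most $2pT<1$, so it is optimal to take the first one whose value is nonzero. Hence $F(S)=\sum_jp(1-p)^{j-1}b_j$. Since
\[
  0\le(1-p)^{j-1}-1+(j-1)p\le T^2p^2/2,
\]
we obtain
\[
  F(S)=p\sum_jb_j-p^2\sum_{i<j}b_j+\xi\qquad\text{with}\quad0\le\xi\le p^3T^3=p^2/T.
\]
The first sum equals $3rd$. In the second sum, each pair $i<j$ contributes $1$, and contributes $1$ more if its later element is high. There are $\binom{2rd}2$ pairs in all, and $\binom{rd}2$ pairs of two high elements. A low element precedes a high one in $d^2\binom r2$ pairs from different rounds, and in exactly $Q(S)$ pairs from the same round. So the second sum equals $\Gamma+Q(S)$.\qed
\end{proof}

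\subsection{Gains for $\inst$}

Put $C:=7prd-p^2\Gamma$.

\begin{lemma}\label{lem:gain}
For some $\xi\in[0,p^2/T]$, we have $OPT_{\inst}=C+p^2\bigl(md/4-m+OPT(\phi)\bigr)+\xi$.
\end{lemma}

\begin{proof}
Consider a run of a policy through the first phase. Let $H$ be the number of heads, and let $G$ be the gain in the first phase plus $F(S)$. Then $OPT_{\inst}$ is the maximum of $\expect[G]$ over all policies. The gain in the first phase is $4pr|S|+mp^2\beta$, where $\beta\le H$ is the number of selected heads minus the number of selected tails.

Define a truth assignment $\tau$. For odd $i$, make $z_i$ true if and only if $z_i\in S$. For even $i$, make $z_i$ true if and only if $a_{z_i}$ shows heads. Let $\unsat(\tau)\le m$ be the number of clauses that $\tau$ leaves unsatisfied. Call the run \emph{faithful} if $S$ is the set of true literals of $\tau$. In a faithful run $\beta=H$ and $Q(S)=\unsat(\tau)$, so Lemma~\ref{lem:phase2} gives
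\begin{equation}\label{eq:faithful}
  0\le G-C-p^2\bigl(mH-\unsat(\tau)\bigr)\le p^2/T.
\end{equation}
We claim that the upper bound in~\eqref{eq:faithful} holds in all other runs too. For this it suffices to show that such runs satisfy $G\le C+p^2(mH-m)+p^2/T$.

\textbf{Case $|S|\ne d$.} If $|S|<d$, then $4pr|S|+F(S)\le6prd+pr|S|\le7prd-pr$. If $|S|=d+1$, then $4pr|S|+F(S)=4pr(d+1)\le7prd-pr$, because $d\ge2$. Also $\Gamma+m\le T^2$, so $pr\ge p^2(\Gamma+m)$. Therefore $G\le7prd-pr+mp^2H\le C+p^2(mH-m)$.

\textbf{Case $|S|=d$.} By Lemma~\ref{lem:phase2}, we have $G\le C+p^2(m\beta-Q(S))+p^2/T$. If $S$ misses both literals of some variable, then $Q(S)\ge m$ and we are done. Otherwise $S$ contains exactly one literal of each variable, so it agrees with $\tau$ on the odd variables. As the run is not faithful, some head is rejected or some tail is selected. Thus $\beta\le H-1$, and the claim follows.

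For odd $i$, the decision on $a_{z_i}$ depends only on the earlier coins and on the policy's own randomness. So $\tau$ is the outcome of a valid strategy for $\phi$, and $\expect[\unsat(\tau)]\ge m-OPT(\phi)$. Conversely, a policy can follow an optimal strategy for $\phi$ and select exactly the true literals, since the coin of an even variable is seen before either of its two decisions. All runs of this policy are faithful, and $\expect[\unsat(\tau)]=m-OPT(\phi)$. Taking expectations in~\eqref{eq:faithful} and using $\expect[H]=d/4$ proves the lemma.\qed
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[of Theorem~\ref{thm:hard}]
The instance $\inst$ and the number $C$ can be computed in polynomial time, and $\inst$ has the stated form. By Lemma~\ref{lem:gain} we have $OPT_{\inst}\le1$. A $(1-n^{-9})$-approximation therefore has additive error at most $T^{-9}=p^2/T$. By Lemma~\ref{lem:gain} again, it determines $OPT(\phi)$ up to an additive error of $2/T$. Since $OPT(\phi)\ge1/2$, this yields an $\alpha$-approximation once $T$ exceeds an absolute constant. The remaining formulas have bounded size and can be solved exactly. The first claim now follows from Lemma~\ref{lem:ssat}.

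Suppose that a polynomial-time policy has expected gain at least $(1-n^{-9})\,OPT_{\inst}$. Its gain always lies in $[0,2n]$. By Chebyshev's inequality, the average over polynomially many simulated runs is within $T^{-9}$ of its expected gain with probability at least $3/4$. This determines $OPT(\phi)$ up to $3/T$, so Lemma~\ref{lem:ssat} gives $\texttt{BPP}=\ps$.\qed
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:eptas}}

\begin{proof}[of Proposition~\ref{prop:lp}]
An \emph{extended state} $\sigma$ consists of a state of $A$ and the number of offers from $Z$ accepted so far. There are at most $W(n+1)$ extended states, and they can be listed by a search from the initial one. The extended state determines whether an offer may be accepted, and which extended state results. A rejection leaves it unchanged.

For $u_t\in A$, let $t^+$ be the index of the next element of $A$, or $n+1$ if there is none. Introduce variables $\mathcal Y_t(\sigma)$ and $\mathcal X_{t,v}(\sigma)$. For the first element of $A$, let $\mathcal Y_t$ be the indicator vector of the initial extended state. Set $\mathcal X_{t,v}(\sigma)=0$ if $(t,v)$ may not be accepted at $\sigma$. For all $u_t\in A$, all $v$ and all $\sigma$, require
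\begin{gather*}
  0\le\mathcal X_{t,v}(\sigma)\le p_{t,v}\,\mathcal Y_t(\sigma),\qquad
  x_{t,v}=\sum_\sigma\mathcal X_{t,v}(\sigma),\\
  \mathcal Y_{t^+}(\sigma)=\mathcal Y_t(\sigma)-\sum_v\mathcal X_{t,v}(\sigma)+\sum_{(v,\sigma')}\mathcal X_{t,v}(\sigma'),
\end{gather*}
where the last sum is over the pairs $(v,\sigma')$ for which accepting $(t,v)$ at $\sigma'$ leads to $\sigma$.

Given a policy, let $\mathcal Y_t(\sigma)$ be the probability of being at $\sigma$ when $u_t$ arrives, and let $\mathcal X_{t,v}(\sigma)$ be the probability of being there and accepting $(t,v)$. These numbers satisfy the constraints, since $v_t$ is independent of the past.

Conversely, given a solution, accept $(t,v)$ at $\sigma$ with probability $\mathcal X_{t,v}(\sigma)/(p_{t,v}\mathcal Y_t(\sigma))$, and reject if $\mathcal Y_t(\sigma)=0$. This policy makes only permitted acceptances. By induction on $t$, it is at $\sigma$ with probability $\mathcal Y_t(\sigma)$ when $u_t$ arrives, so its marginal vector is $x$. For a given $x\in\pol^A(Z,s)$, such a solution is found by linear programming.\qed
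\end{proof}

\end{document}
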